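\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\cocycles}{\mathcal{C}}
\newcommand{\Av}{\mathsf{M}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\less}{\lesssim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Continuity of the Lyapunov exponents]{Continuity of the Lyapunov exponents of conservative Anosov diffeomorphisms and of their smooth cocycles}
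\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all Lyapunov exponents of a $C^\infty$ linear cocycle over a volume preserving Anosov diffeomorphism depend continuously on the cocycle and on the diffeomorphism. The dimensions of the base and of the fiber are arbitrary, and no fiber bunching, domination or irreducibility is assumed. In particular, the Lyapunov spectrum of a conservative Anosov diffeomorphism is continuous in the $C^\infty$ topology. Near a gap in the spectrum we obtain large deviation type estimates that are uniform in the data, and a log-H\"older modulus of continuity. The proof shows that a maximal family of slow directions is smooth and invariant outside of a rare set, and that a single passage through this set cannot destroy the growth of the cocycle.
\end{abstract}

\maketitle

\section{Definitions, the setup and statement}\label{setup}

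Let $M$ be a closed connected Riemannian manifold with normalized volume $\mu$. A diffeomorphism $f$ of $M$ is \emph{Anosov} if there is an invariant splitting $TM=E^s\oplus E^u$ into a uniformly contracted and a uniformly expanded bundle. It is \emph{conservative} if it preserves $\mu$. Smooth conservative Anosov diffeomorphisms are ergodic.

By a \emph{smooth cocycle} we mean a pair $(f,A)$, where $f$ is a conservative $C^\infty$ Anosov diffeomorphism and $A\colon M\to\GL(d,\R)$ is $C^\infty$. These pairs form a space $\cocycles_d$, which carries the $C^\infty$ topology. The base dynamics is thus part of the data. The iterates are
$$A^{(n)}(z)=A(f^{n-1}z)\cdots A(fz)\,A(z),$$
and the Lyapunov exponents $L_1\ge\dots\ge L_d$ are determined by
$$\Lambda_k:=L_1+\dots+L_k=\lim_{n\to\infty}\int\frac1n\log\norm{\wedge_kA^{(n)}}\,d\mu .$$
For $k=1$, the integral at scale $n$ is denoted by $L_1^{(n)}(f,A)$.

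\subsection{Large deviation type estimates}
Duarte and Klein \cite{DK,DKbook} reduced the continuity of the exponents, over a fixed base, to a \emph{uniform} large deviation type (LDT) estimate. What is needed is that, near each cocycle with $L_1>L_2$, the function $\frac1n\log\norm{A^{(n)}}$ be close to its mean outside of a set whose measure decays at least like a power of $n$, with constants that do not depend on the cocycle. We prove such an estimate in $\cocycles_d$.

Over a hyperbolic base the difficulty comes from reducible cocycles, as Furstenberg and Kifer \cite{FK} showed for random products. In that setting continuity was proved by Bocker and Viana \cite{BV} for $d=2$ and by Avila, Eskin and Viana \cite{AEV} for all $d$; see \cite{TV,Bar} for pointwise moduli of continuity. Backes, Brown and Butler \cite{BBB} treated two-dimensional H\"older cocycles that are \emph{fiber bunched}, that is, nearly conformal compared with the hyperbolicity of the base (see also \cite{FM}). Without bunching, continuity can fail in the H\"older topology \cite{BV,But}, and the role of this condition is singled out as an open question in \cite{AEV}.

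\subsection{The Avalanche Principle}
We use the following form \cite[Proposition 1.1]{DK} of the Avalanche Principle of Goldstein and Schlag \cite{GS}. It is proved in \cite{DKbook}.

\begin{proposition}\label{AP}
There are $c,C>0$ with the following property. Let $0<\varepsilon<1$ and $0<\varkappa\le c\varepsilon^2$. Suppose that $g_0,\dots,g_{l-1}\in\GL(d,\R)$ satisfy $\norm{\wedge_2g_i}<\varkappa\norm{g_i}^2$ and $\norm{g_ig_{i-1}}>\varepsilon\norm{g_i}\norm{g_{i-1}}$ for all $i$. Then
$$\Bigl|\log\norm{g_{l-1}\cdots g_0}+\sum_{i=1}^{l-2}\log\norm{g_i}-\sum_{i=1}^{l-1}\log\norm{g_ig_{i-1}}\Bigr|\le C\,l\,\frac{\varkappa}{\varepsilon^2}.$$
\end{proposition}

\subsection{Continuity theorem of the Lyapunov exponents}

\begin{theorem}\label{main}
For every $d$, all Lyapunov exponents $L_k\colon\cocycles_d\to\R$ are continuous.

Moreover, if $L_k>L_{k+1}$ at some point of $\cocycles_d$, then there are a neighborhood $\mathcal U$ of that point and constants $c,C>0$ such that the following hold.
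\begin{enumerate}
\item For all $(f,A)\in\mathcal U$ and $n\ge1$,
\begin{equation}\label{LDT}
\int\Bigl|\frac1n\log\norm{\wedge_kA^{(n)}}-\Lambda_k(f,A)\Bigr|\,d\mu\le Cn^{-c}.
\end{equation}
\item If $(f,A),(f',A')\in\mathcal U$ are at $C^0$ distance $h<1/2$, then
$$|\Lambda_k(f,A)-\Lambda_k(f',A')|\le C\,\bigl(\log\tfrac1h\bigr)^{-c}.$$
\end{enumerate}
\end{theorem}

By Markov's inequality, \eqref{LDT} gives a uniform fiber-LDT in the sense of \cite{DK}. The theorem covers Schr\"odinger cocycles with any smooth potential, at all couplings and energies. It also applies to the derivative of $f$.

\begin{corollary}\label{cor}
The Lyapunov exponents of $Df$ with respect to $\mu$ are continuous functions of the conservative Anosov diffeomorphism $f$ in the $C^\infty$ topology.
\end{corollary}

In the $C^1$ topology, continuity fails at every such $f$ whose Oseledets splitting is not dominated \cite{BoV}. The smooth continuity theorems of \cite{BCS,BLT} concern the sum of the positive exponents, which for an Anosov map is the integral of a continuous function. Theorem~\ref{main} is a hyperbolic counterpart of the theorem of Bourgain and Jitomirskaya \cite{BJ} on analytic cocycles over rotations, where $C^\infty$ regularity is not enough \cite{WY}. Our exponent $c$ is not explicit, and we do not treat Gibbs measures other than volume.

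\smallskip

Growth is lost when a vector that was fast in the past is annihilated by a covector that is fast in the future. Following Pujals and Rodriguez Hertz \cite{PRH}, we call such a point critical. To show that critical points are rare, we take a slow family of covectors of maximal rank (Section~\ref{slow}). The idea of an induction on the dimension of a slow subspace comes from \cite{AEV}. The family is smooth along stable leaves, by an argument in the spirit of Yomdin \cite{Y1} (Section~\ref{leaves}). A dimension count, related to Journ\'e's lemma \cite{J,dlL}, makes it smooth in all directions (Section~\ref{joint}). The family is then invariant outside of rare holes (Section~\ref{holes}), and a critical orbit must visit two distant holes (Section~\ref{critical}). A multiscale argument of the kind used in \cite{vDK} gives the inductive step (Section~\ref{induction}), and the theorem follows in Section~\ref{final}.

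The main point of difference with \cite{AEV,BBB} is that there are no holonomies, hence no stationary measures on projective space. The dimension count takes their place. It needs no smoothness of the invariant foliations, and this is what allows $f$ to vary.

\section{Smoothness along stable leaves}\label{leaves}

\subsection{Conventions}
In Sections~\ref{leaves}--\ref{induction} we are given a convergent sequence $(f_\nu,A_\nu)\to(f_\infty,A_\infty)$ in $\cocycles_d$ and integers $n_\nu\to\infty$. We drop the index $\nu$. All objects may depend on it, and all estimates are asserted for large $\nu$. The symbol $o(1)$ refers to $\nu\to\infty$, $t\ll t'$ means $t=o(t')$, and \emph{most} means a proportion $1-o(1)$. An estimate proved for every sequence of choices is uniform in these choices, since we can make the worst choice for each $\nu$. Times are rounded to integers without comment.

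There will be fixed parameters $\eta,P,P',N$ and an order of differentiability $r$, which is chosen last. It is essential that the constants $c,C,c_i,C_i$ do \emph{not} depend on these parameters. The implicit constants in $\less$ may depend on them. We let $m$ be the power of two in $(\frac12c_0\log n,\,c_0\log n]$. The constant $c_0$ depends only on the base dynamics and is fixed in Section~\ref{holes}.

Write $A^{[s,t]}(z)=A^{(t-s)}(f^sz)$. This matrix and its inverse \emph{transport} vectors, covectors (row vectors) and subspaces between the times $s$ and $t$. On Grassmannians, transport is $e^{C|t-s|}$-Lipschitz. The \emph{span} of a nonzero decomposable $k$-covector $\xi_1\wedge\dots\wedge\xi_k$ is that of the $\xi_i$. For $k$-covectors $\omega,\omega'$ we denote by $\omega\times\omega'$ their product in $\wedge_2(\wedge_k(\R^d)^*)$. The distance between their spans is comparable to $|\omega\times\omega'|/(|\omega||\omega'|)$.

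The \emph{mirror} of $(f,A)$ is the cocycle $(f^{-1},(A\circ f^{-1})^T)$. It has the same exponents, also at finite scales. Passing to it exchanges past with future, stable with unstable, and vectors with covectors.

\subsection{The base dynamics}
Let $W^s(z,\rho)$ and $W^u(z,\rho)$ be the discs of radius $\rho$ in the leaves through $z$. We rescale the metric so that discs of radius $10$ are local leaves. The following facts are standard \cite{Bow,BS}, with constants $\alpha,\theta\in(0,1)$.

\begin{enumerate}
\item[(B1)] The leaves are uniformly $C^r$. The splitting and the local leaves depend $\alpha$-H\"older continuously on the point. For $j\ge0$, the derivatives of orders $1,\dots,r$ of $f^j$ along a local stable leaf are $\less\theta^j$, and the first one is at most $C\theta^j$.
\item[(B2)] Local holonomies have Jacobians between $1/C$ and $C$. In local product coordinates, $\mu$ is comparable to the product of the leaf volumes.
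\item[(B3)] There is a Markov partition of small diameter. Let $\F_I$ be the $\sigma$-algebra generated by the itinerary at the times in $I$, and let $\F_p=\F_{[-p,p]}$. The atoms of $\F_p$ have diameter at most $C\theta^p$ and measure at least $e^{-Cp}$. If $E\in\F_{(-\infty,0)}$, $E'\in\F_{[j,\infty)}$ and $j\ge0$, then
\begin{equation}\label{mix}
|\mu(E\cap E')-\mu(E)\mu(E')|\le C\theta^j\mu(E)\mu(E').
\end{equation}
\item[(B4)] The atoms $W$ of $\F_{[0,\infty)}$ are the \emph{stable plaques}. The conditional measures $\mu_W$ are comparable to leaf volume, and $f^{-j}_*\mu_W$ is a convex combination of such measures.
\end{enumerate}

The mirror statements hold as well. The constants are uniform in $\nu$: by structural stability we may use the images of one partition for $f_\infty$ under conjugacies that tend to the identity, and then $\mu$ is a Gibbs measure on a fixed mixing subshift, for a potential of bounded H\"older norm. With this choice, any $o(1)$-neighborhood of the boundary of the partition has measure $o(1)$.

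\subsection{A Remez inequality}
If $S$ is a ball or a leaf disc of radius $\rho$, we use the scaled norm
$$\norm{F}_S=\max_{0\le i\le r}\ \rho^i\sup_S|D^iF| ,$$
which is infinite when $F$ is not $C^r$ on $S$. The next inequality is of the type studied in \cite{Y2}.

\begin{lemma}\label{remez}
Let $F$ be a vector valued $C^{j+1}$ function on a Euclidean unit ball $S$, where $j<r$. If $Z\subset S$ has density $\delta$, then
$$\sup_S|F|\less\delta^{-j}\sup_Z|F|+\sup_S|D^{j+1}F|.$$
\end{lemma}

\begin{proof}
Let $|F|$ be maximal at $w$. In polar coordinates at $w$, some ray meets $Z$ in a set of length $\gtrsim\delta$. Choose $j+1$ points of this set at mutual distances $\gtrsim\delta$. Apply Lagrange's formula with remainder to the component of $F$ in the direction of $F(w)$.
\end{proof}

\begin{lemma}[propagation of smallness]\label{prop}
Let $b>0$, $b'\ge1$ and $2\le P\le r$. Let $S'\subset S$ be concentric balls whose radii have ratio at most $e^{-bq}$. Suppose that $\norm{F}_S\less1$ and that $|F|\less e^{-Pq}$ on a set of density at least $e^{-b'q}$ in $S'$. Then $|F|\less e^{-cPq}$ on $S'$, where $c=\frac12\min\{1,b/b'\}$.
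\end{lemma}

\begin{proof}
Apply Lemma~\ref{remez} on $S'$ with $j=\lfloor P/2b'\rfloor$.
\end{proof}

\subsection{Pull-backs become tame}
A \emph{field} is a measurable function $\phi$, on $M$ or on a leaf, whose values are $k$-covectors or tuples of covectors. Its pull-backs are $\phi_j(z)=\phi(f^jz)\circ A^{(j)}(z)$.

\begin{definition}
Let $\phi(z)\ne0$. The field $\phi$ has \emph{roughness at most $X$} at $z$ if $\norm{\phi}_{W^s(z,e^{-X})}\le e^X|\phi(z)|$. It is \emph{$s$-tame} at $z$ if $\norm{\phi}_{W^s(z,1)}\le n^{C_0}|\phi(z)|$, where $C_0$ is the constant of the next lemma. We define \emph{$u$-tame} in the same way.
\end{definition}

\begin{lemma}\label{growth}
There is $C_0$ with the following property. Let $\log n\le X\le n$, let $W$ be a stable plaque and let $\phi$ be a field on its leaf. For $z\in W$ outside of a set of $\mu_W$-measure $1/n$, if $\phi$ has roughness at most $X$ at $z$, then $\phi_j$ is $s$-tame at $f^{-j}z$ for all $j\in[C_0X,n]$.
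\end{lemma}

\begin{proof}
Put $z_j=f^{-j}z$ and $\Theta_j=\norm{\phi_j}_{W^s(z_j,1)}/|\phi_j(z_j)|$. By (B1), the chain rule and the invertibility of $A$, there is $C$ such that for $Y\ge1$ and $i\ge CY$,
\begin{equation}\label{zoom}
\norm{\phi_j}_{W^s(z_j,e^{-Y})}\le\Theta|\phi_j(z_j)|\quad\Longrightarrow\quad\Theta_{j+i}\less e^{Ci}\Theta .
\end{equation}
In particular, $\Theta_j\le e^{C'X}$ for $j=\lceil CX\rceil$.

Fix an integer $l\ge8C^2$; we assume $r>l$. Let $Y\ge Y_0:=13\,l\log n$ and $\rho=e^{-Y/l}$. Cover each plaque of $f^{-j}W$ by discs of radius $\rho$ whose doubles have bounded overlap. Let $S$ be one of these doubles, and suppose that it contains a point $z_j$ with $\Theta_j\le e^Y$. Then the scaled derivatives of $\phi_j$ on $S$ of orders greater than $l$ are $\less\rho\sup_S|\phi_j|$. Taylor's formula and Lemma~\ref{remez} give
$$\norm{\phi_j}_S\less\sup_S|\phi_j|\less n^{3l}|\phi_j(w)|$$
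for $w\in S$ outside of a set of density $n^{-3}$. By (B4) and \eqref{zoom}, outside of a set of $\mu_W$-measure $\less n^{-3}$,
$$\Theta_j\le e^Y\quad\Longrightarrow\quad\Theta_{j+i}\le e^{Y/2}\ \text{ for all } i\in[CY/l,\,2CY/l].$$
We impose this for all $j\le n$ and for the $O(\log n)$ relevant values $Y=2^sY_0$. By successive halving, $\log\Theta_j$ falls below $Y_0$ in a time $O(X)$. All times that are at least $CY_0/l$ later are then reached by steps with $Y=Y_0$.
\end{proof}

Applied to the mirror cocycle and to the inverse cocycle, the lemma shows that push-forwards of vectors and of covectors become $u$-tame.

\section{From leafwise to joint smoothness}\label{joint}

In this section, a \emph{polynomial} is a polynomial of degree $\less1$ in exponential coordinates at a point $z_0$. We put $\beta=\alpha/8$.

\begin{proposition}\label{count}
There is $C_*\ge4$ with the following property. Given $\eta>0$, let $P$ be large enough, and then let $r$ be large enough and $\delta_0>0$ small enough. Let $q\ge m$, $\rho=e^{-q}$ and $S=B(z_0,4\rho)$. Let $G$ have density $1-\delta\ge1-\delta_0$ in $B(z_0,C_*\rho)$. Let $\omega^+$ be a field of decomposable $k$-covectors, with span $K^+$, which is $s$-tame on $G$.

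\smallskip
\noindent{\rm(a)} Suppose that on $G$ a matrix field $U$ is $u$-tame and satisfies $|\zeta U|\le e^{-rq}|\zeta|\norm{U}$ for $\zeta\in K^+$. Then there are polynomial covector fields $\xi_1,\dots,\xi_k$ with $\norm{\xi_i}_S\le1$ and $\sup_S|\xi_1\wedge\dots\wedge\xi_k|\gtrsim1$, such that $|\xi_iU|\le e^{-Pq}\norm{U}$ on $S$ outside of a set of density $\less\delta$.

\smallskip
\noindent{\rm(b)} Suppose that on $G$ a field $\omega^-$ of decomposable $k$-covectors is $u$-tame, and that its span $K^-$ satisfies $\dist(K^+,K^-)\le e^{-rq}$. Then there is a polynomial field $\Phi$ of decomposable $k$-covectors such that:
\begin{enumerate}
\item[(i)] $\norm{\Phi}_{B(z_0,\rho^{1-\beta})}\le1$;
\item[(ii)] $|\Phi|\ge e^{-\eta Pq}$ on $S$ outside of a set of density $n^{-3}$;
\item[(iii)] $|\Phi\times\omega^+|\le e^{-Pq}|\omega^+|$ at each $z\in G\cap B(z_0,2\rho)$ for which $G$ fills half of $W^s(z,\rho)$.
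\end{enumerate}
Constant factors in the definition of tameness do not affect the statement.
\end{proposition}

The point of (b) is that the degeneracy in (ii) is negligible compared with the precision in (iii).

\begin{proof}
We may assume $k\ge1$. Put $\sigma=\rho^{\alpha/4}$ and $\Theta=n^{C_0}$. Since $q\ge m$, both $n$ and $\Theta$ are at most $\sigma^{-C}$.

\emph{Coordinates.} Use exponential coordinates $(x,y)\in E^s(z_0)\times E^u(z_0)$. Take a constant multiple of $\rho$ as the unit of length, and choose $C_*$, so that
$$S\subset\{|x|,|y|\le\tfrac12\}\subset\{|x|,|y|\le2\}\subset B(z_0,C_*\rho).$$
For $|a|,|b|\le1$, the unstable leaf through $(a,0)$ is a graph $x=a+\varphi_a(y)$, and the stable leaf through $(0,b)$ is a graph $y=b+\psi_b(x)$. The \emph{short piece} of a leaf is the part where its parameter has norm at most $2$, and the \emph{long piece} is the part where it has norm at most $1/\sigma$. By (B1), on long pieces
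$$|D^i\varphi_a|,\ |D^i\psi_b|\less\sigma^{2i}\qquad(1\le i\le r).$$
The two leaves meet at a point $[a,b]=(a,b)+O(\sigma^2)$.

On each leaf whose short piece meets $G$, multiply the tame field by a constant so that its $C^r$ norm on the unscaled disc of radius $1/2$ is one. Then its length is $\gtrsim1/\Theta$ at the points of $G$ in the short piece, and its $i$-th derivative in our coordinates is $\less\sigma^{2i}$.

\emph{The count.} Let $\Pol_N$ be the space of polynomials of degree at most $N$ in $x$ and at most $N$ in $y$, and let $\mathsf d_N$ be its dimension. Put $h=\lceil\sqrt N\rceil$ and $N'=N+h$, so that $\mathsf d_{N'}\le(1+CN^{-1/2})\mathsf d_N$. We assume $r\ge3N$. For $p=\sum p_{ij}x^iy^j$ let
$$|p|_\X=\max|p_{ij}|\,\sigma^{-\max\{|i|,|j|\}} .$$
This is equivalent to the supremum of $|p|$ on the cross
$$\X=\{|x|\le1,\ |y|\le1/\sigma\}\cup\{|x|\le1/\sigma,\ |y|\le1\}.$$

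In the open unit balls of $E^s(z_0)$ and $E^u(z_0)$, fix sets that are unisolvent for polynomials of degree $N'$. Perturb them at random by a small fixed amount. By (B2), we find uniformly unisolvent sets $\{a_i\}$ and $\{b_j\}$ with the following properties. All the $\mathsf d_{N'}$ points $[a_i,b_j]$ lie in $G$. All $a$ outside of a set of measure $\less\delta$ are \emph{good}, meaning that $[a,b_j]\in G$ for every $j$. The same holds for $b$.

Let $V$ be the space of covector fields $\xi$ with components in $\Pol_N$ that lie in $K^+$ at every point $[a_i,b_j]$. Then
\begin{equation}\label{dim}
\dim V\ge d\,\mathsf d_N-(d-k)\,\mathsf d_{N'}\ge(k-CN^{-1/2})\,\mathsf d_N .
\end{equation}

Let $\xi\in V$ with $|\xi|_\X=1$, and let $F$ be the restriction of $\xi\wedge\omega^+$ to a normalized stable leaf. In the variables $(\sigma x,y)$ the polynomial $\xi$ has bounded coefficients. When we differentiate $F$ in $x$, at most $N$ derivatives fall on the powers of $\sigma x$, and each of them gains a factor $\sigma$. Every other derivative gains $\sigma^2$. Hence, on the long piece,
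\begin{equation}\label{rem}
|D^{N'+1}F|\less\sigma^{N+2h+2}.
\end{equation}
The same bound holds for $\xi U$ and for $\xi\wedge\omega^-$ on unstable leaves.

On the leaf $b_j$, the function $F$ vanishes on a unisolvent set. By \eqref{rem}, it is $\less\sigma^{N+2h}$ on the short piece. If $a$ is good, it follows that $\dist(\xi,K^+)\less\Theta\sigma^{N+2h}$ at all the points $[a,b_j]$. These points are unisolvent on the leaf $a$. A second interpolation gives, on its short piece,
\begin{equation}\label{short}
|\xi U|\less\Theta\sigma^{N+2h}\ \text{ in case (a)},\qquad|\xi\wedge\omega^-|\less\Theta\sigma^{N+2h}\ \text{ in case (b)}.
\end{equation}

\emph{Proof of} (a). For large $N$ we have $\dim V>(k-1)\mathsf d_N$. Any such space contains $k$ fields with nonzero exterior product, since otherwise evaluation on a unisolvent set for $\Pol_N$ would embed it in a space of dimension $(k-1)\mathsf d_N$. By compactness of the Grassmannian, we can choose them with $\norm{\xi_i}_S\le1$ and $\sup_S|\xi_1\wedge\dots\wedge\xi_k|\gtrsim1$. As $|\xi_i|_\X\less\sigma^{-N}$, \eqref{short} gives $|\xi_iU|\less\Theta^2\sigma^{2h}\norm U$ at the points of $G$ on good unstable leaves. It remains to take $N$ large.

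\emph{Proof of} (b). Take $N=\lceil4P/\alpha\rceil$. By symmetry, \eqref{short} also holds for $\xi\wedge\omega^+$ on good stable leaves. The Taylor coefficients up to order $N'$ satisfy the same bound. Together with \eqref{rem}, this gives $|\xi\wedge\omega^\pm|\less\Theta\sigma^h$ on the long pieces of good leaves.

Choose a set $I$ of $k$ indices such that the Pl\"ucker coordinates satisfy $|\omega_I^\pm|\ge c|\omega^\pm|$ for a definite proportion of the points $[a,b]\in G$. A definite proportion of the leaves of each family are good and contain such a point. On such a leaf, Lemma~\ref{remez} with $\sigma^j\ll1/\Theta$ shows that $|\omega^\pm_I|\gtrsim1/\Theta$ on half of the long piece. Let $\xi_I$ consist of the components of $\xi$ with indices in $I$. At these points
$$|\xi|\less\Theta\,\bigl(|\xi_I|+|\xi\wedge\omega^\pm|\bigr)\less\Theta|\xi_I|_\X+\Theta^2\sigma^h .$$
Replacing a long piece by the flat one $\{x=a\}$ or $\{y=b\}$ changes $\xi$ by $\less\sigma$. Thus $|\xi|\less\Theta|\xi_I|_\X+\sigma$ on a definite proportion of each arm of $\X$. By Lemma~\ref{remez} for polynomials, and by homogeneity,
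\begin{equation}\label{inj}
|\xi|_\X\less\Theta\,|\xi_I|_\X\qquad(\xi\in V).
\end{equation}

So $\xi\mapsto\xi_I$ is injective on $V$. By \eqref{dim}, its image has codimension at most $CN^{-1/2}\mathsf d_N$ in $\Pol_N^k$. Given $\eta'>0$, this is less than $\mathsf d_{\eta'N}$ when $N$ is large. Hence for each $i\in I$ there is $\xi^i\in V$ with $|\xi^i|_\X=1$ and $\xi^i_I=p_ie_i$, where $p_i\in\Pol_{\eta'N}$ and $e_i$ is a coordinate covector. Put $\Phi=\sigma\bigwedge_{i\in I}\xi^i$.

Property (i) holds because $\max\{|i|,|j|\}\ge(|i|+|j|)/2$ and $\rho\sigma^{-1/2}=\rho^{1-\beta}$. By \eqref{inj}, $\sup_S|p_i|\gtrsim\sigma^{\eta'N}/\Theta$. We have $|\Phi|\ge\sigma\prod|p_i|$, and the product has degree at most $2k\eta'N$. By Lemma~\ref{remez}, $|\Phi|\ge e^{-C\eta'Nq}$ outside of a set of density $n^{-3}$. This is (ii), if $\eta'$ is small.

Let $z$ be as in (iii). By (B2), a quarter of $W^s(z,\rho)$ consists of points of $G$ on good unstable leaves. There, \eqref{short} gives $|\xi^i\wedge\omega^+|\less\Theta^2\sigma^{N+2h}$. By \eqref{rem} and Lemma~\ref{remez}, the same holds at $z$. Therefore $\dist(\xi^i(z),K^+(z))\less\Theta^3\sigma^{N+2h}\ll\sigma^N$, which implies (iii).
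\end{proof}

\section{Slow subspaces of maximal rank}\label{slow}

From now on we assume that the limit cocycle has a gap, and that no growth has been lost at scale $n$. After multiplication by a constant, this means that
\begin{equation}\label{standing}
L_1(f_\infty,A_\infty)=0,\qquad L_2(f_\infty,A_\infty)=-\gamma<0,\qquad L_1^{(n)}(f,A)\ge-o(1).
\end{equation}
A length $t$ is \emph{admissible} if $t=n^{1-o(1)}$ and $t\ll n$.

\subsection{Regular points}
We use the following \emph{counting principle}. Let $E\in\F_p$, where $p\less\log n$ and $\mu(E)=o(1)$. Then, outside of a set of measure $n^{-1/2}$, every interval $I\subset[-3n,3n]$ contains at most $o(1)|I|+2n^{0.9}$ times $j$ with $f^jz\in E$. The same holds for times in $m\Z$, counted with weight $m$. This follows from \eqref{mix} and Chebyshev's inequality on blocks of length $n^{0.9}$.

By subadditivity, for each fixed $l$ the function $\frac1t\log\norm{A^{(t)}}$ is bounded above by a Birkhoff average of $\frac1l\log\norm{A^{(l)}}$, up to $O(l/t)$. The same is true for $\wedge_2A$. Hence, by \eqref{mix}, if $t\to\infty$ then most points satisfy
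\begin{equation}\label{upper}
\norm{A^{(t)}}\le e^{o(t)},\qquad\norm{\wedge_2A^{(t)}}\le e^{-\gamma t+o(t)}.
\end{equation}
Since $L_1^{(t)}\ge L_1^{(n)}-Ct/n$, it follows from \eqref{standing} that
\begin{equation}\label{typical}
\log\norm{A^{(t)}(z)}=o(t)\quad\text{for most $z$, whenever }1\ll t\ll n .
\end{equation}

For $t=m$, the norms in \eqref{upper} vary by a bounded factor on atoms of $\F_{Cm}$. So the counting principle applies to the failure of \eqref{upper}. We call the points where its conclusion holds \emph{regular}. Averaging over the residues modulo $m$, we find that for regular points and all intervals $I\subset[-3n,3n]$,
\begin{equation}\label{regular}
\log\norm{A^I}\le o(1)|I|+Cn^{0.9},\qquad\log\norm{\wedge_2A^I}\le(o(1)-\gamma)|I|+Cn^{0.9}.
\end{equation}

A \emph{solution} at $z$ is a sequence of nonzero vectors with $v_t=A^{[s,t]}(z)v_s$. It is \emph{$(a,b)$-steady} on an interval if
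$$\log|v_t|-\log|v_s|\ge-a(t-s)-b\qquad\text{for all $s\le t$ in that interval.}$$
A \emph{dual solution} is a sequence of nonzero covectors with $\chi_s=\chi_tA^{[s,t]}(z)$. It is $(a,b)$-steady if $\log|\chi_s|-\log|\chi_t|$ satisfies the same bound.

A space $K$ of covectors is \emph{slow} at $z$ if $|\zeta A^{[-m,0]}(z)|\le e^{-\gamma m/2}|\zeta|$ for all $\zeta\in K$. It is \emph{very slow} if this holds with $3\gamma/4$ in place of $\gamma/2$.

\begin{lemma}\label{annih}
Let $z$ be regular, and let $I=[s-t,s]\subset[-n,n]$ have admissible length. Let $v$ be a solution that is $(o(1),o(t))$-steady on $I$. Let $K$ be a space of covectors at time $s$ with $|\zeta(v_s)|\le e^{-Ct}|\zeta||v_s|$ for $\zeta\in K$, where $C$ is large. Then the pull-back of $K$ is very slow for most times in $I$.
\end{lemma}

\begin{proof}
The numbers $\log|v_j|-\log|v_{j-m}|$, $j\in I$, have sum at least $-o(mt)$. By regularity, their positive parts have sum $o(mt)$. So most of them are $o(m)$. For any matrix $g$, vector $w\neq0$ and covector $\zeta$,
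\begin{equation}\label{wedge}
|\zeta g|\le\norm{\wedge_2g}\,\frac{|w|}{|gw|}\,|\zeta|+\norm g\,\frac{|\zeta(gw)|}{|gw|},
\end{equation}
as one sees by projecting $\zeta$ onto the annihilator of $gw$. Apply this with $g=A^{[j-m,j]}$ and $w=v_{j-m}$. The last term is negligible, because transport preserves the pairing.
\end{proof}

\subsection{The maximal rank}

\begin{definition}
A \emph{slow system} of rank $k$ and admissible length $t$ consists of a stable plaque $W$ and a field $\omega$ of decomposable $k$-covectors on its leaf with the following property. For most $z\in W$, the field has roughness $o(t)$ at $z$, and the pull-back of its span is slow for most times in $[-t,0]$.
\end{definition}

Systems of rank $0$ exist trivially. Let $k$ be the largest rank of a slow system, among all subsequences and all admissible lengths. We pass to a subsequence that carries such a system, of length $t_0$. We then do the same for the mirror cocycle. Its objects will be marked with a star. Finally, we fix an admissible length
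$$\ell\ll\min\{t_0,t_0^*\}.$$

By maximality, $k+1$ independent smooth covector fields are unlikely to annihilate a steady solution.

\begin{lemma}\label{NC}
There is $C_1$ with the following property. Let $t\ll X$ be admissible. Let $\omega$ be a field of decomposable $k$-covectors on $M$, with span $K$, and let $\xi$ be a covector field. For $z$ outside of a set of measure $(t/X)^{100}+2n^{-1/2}$, the two conditions below imply that $\dist(\xi(z),K(z))\le e^{-X}$.
\begin{enumerate}
\item[(i)] $\omega$ has roughness at most $X$ at $z$, and $\norm{\xi}_{W^s(z,e^{-X})}\le e^X$.
\item[(ii)] There is a solution with $|v_0|=1$, which is $(o(1),o(t))$-steady on $[-C_1X,0]$, such that $|\zeta(v_0)|\le e^{-C_1X}$ for $\zeta=\xi(z)$ and for all unit $\zeta\in K(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the set where (i) and (ii) hold and the conclusion fails. On $Z$ the field $\Omega=\xi\wedge\omega$ has roughness at most $4X$, and unit covectors in its span satisfy $|\zeta(v_0)|\le e^{(3-C_1)X}$. Remove from $Z$ the irregular points and the exceptional set of Lemma~\ref{growth}.

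For $j\in[4C_0X,8C_0X]$, let $E_j$ be the event that $\Omega_j$ is $s$-tame at $f^{-j}z$ and that the pull-back of its span is very slow for most times in $[-j-t,-j]$. If $C_1$ is large, Lemmas~\ref{growth} and~\ref{annih} show that $Z\subset E_j$ for all these $j$.

Let $E_j'$ be the union of the atoms of $\F_{[-j-Ct,\infty)}$ that meet $E_j$. If $C$ is large, the pull-backs in question vary by less than $e^{-t}$ on such an atom. So on $E'_j$ the field $\Omega_j$ has roughness $o(t)$, and its pull-back is slow for most times in $[-j-t,-j]$.

There is $\delta>0$, independent of $\nu$ and $j$, such that the conditional probability of $E_j'$ given $\F_{[-j,\infty)}$ is at most $1-\delta$. Otherwise $\Omega_j$ would define a slow system of rank $k+1$ along a subsequence. Using values of $j$ spaced $Ct$ apart, we get $\mu(Z)\le(1-\delta)^{cX/t}\le(t/X)^{100}$.
\end{proof}

\subsection{An almost invariant field}

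\begin{lemma}\label{ambient}
Given $P'\ge1$, let $r$ be large enough. There is a field $\tilde\omega$ of decomposable $k$-covectors on $M$, with span $\tilde K$, such that:
\begin{enumerate}
\item[(i)] for most $z$, $\tilde K(z)$ is slow and $\norm{\tilde\omega}_{B(z,e^{-2\ell})}\le2|\tilde\omega(z)|$;
\item[(ii)] uniformly in $0\le j\le P'\ell$, for most $z$,
$$\dist\bigl(\tilde K(z),\,\tilde K(f^jz)A^{(j)}(z)\bigr)\le e^{-P'\ell}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=(1+4/\gamma)r\ell$ and $U(z)=A^{[-t,0]}(z)$. For most $z$ we have $\norm{U(z)}=e^{o(\ell)}$ by \eqref{typical}, and $U$ is $u$-tame at $z$ by the mirror of Lemma~\ref{growth}.

Let $(W,\omega)$ be the maximal system. By Fubini's theorem and Lemma~\ref{growth}, there is $i\in[t_0/2,t_0-t]$ such that for most $z\in W$ the pull-back is $s$-tame at time $-i$ and slow for most times in $[-i-t,-i]$. At the points $f^{-i}z$ so obtained, $|\zeta U|\le e^{-\gamma t/3}|\zeta|$ on the span of $\omega_i$.

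By \eqref{mix}, the measures $f_*^{-i}\mu_W$ and $\mu$ are comparable on $\F_{[0,Ct]}$. So most atoms $E$ of this algebra contain a plaque $W_E$ of $f^{-i}W$ in which most points have the properties above. Extend $\omega_i$ from the local leaf of $W_E$, making it constant along parallel transversals in a chart. Use this extension on the local stable leaves through $E$. This defines one field $\omega^+$ for each Markov rectangle. A point of $E$ is joined to $W_E$ by an unstable path of length $O(\theta^{Ct})$. By (B2), if $C$ is large, then for most points $\omega^+$ is $s$-tame up to constant factors, and $|\zeta U|\le e^{-\gamma t/4}|\zeta|\norm U$ on its span.

Partition $M$ into the Voronoi cells of a maximal $e^{-\ell}$-separated set. For most centers $z_0$, the ball $B(z_0,C_*e^{-\ell})$ lies in one rectangle, and Proposition~\ref{count}(a) applies with $q=\ell$, $\delta=o(1)$ and a large precision exponent $P''$. Put $\tilde\omega=\xi_1\wedge\dots\wedge\xi_k$ on the corresponding cell. Most points are farther than $e^{-2\ell}$ from the boundaries of the cells, and by Lemma~\ref{remez} most points satisfy $|\tilde\omega|\ge1/n$. This gives the norm bound in (i). It also gives, for most points,
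\begin{equation}\label{kills}
|\zeta U|\le e^{-P''\ell/2}|\zeta|\qquad(\zeta\in\tilde K).
\end{equation}

Let $v$ be a solution with $|v_0|=1$ such that $v_{-t}$ is most expanded by $U$. By \eqref{regular}, for most points $|v_s|=e^{o(\ell)}$ throughout $[-t,0]$. So $v$ is $(0,o(t_1))$-steady there, for some admissible $t_1\ll\ell$. We apply Lemma~\ref{NC}, with $t_1$ and $X=CP'\ell$, to $\tilde\omega$ and to each of the fields $(\xi_l\circ f^j)A^{(j)}$. If $P''$ is a large multiple of $P'$, condition (ii) of that lemma follows from \eqref{kills} and the identity
$$A^{(j)}(z)\,U(z)=U(f^jz)\,A^{(j)}(f^{-t}z).$$
Hence these $k$ covectors are within $e^{-X}$ of $\tilde K(z)$. Their exterior product has length at least $e^{-Cj}/n$, and this proves (ii).

By \eqref{kills} and Lemma~\ref{annih}, there is $j\le\ell$ such that for most $z$ the pull-back of $\tilde K(z)$ is very slow at time $-j$. By (ii), $\tilde K(f^{-j}z)$ is then slow for most $z$.
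\end{proof}

\section{Local fields and their holes}\label{holes}

The field $\tilde K$ is smooth only at an exponentially small scale. We now use its invariance to describe it at all scales up to $e^{-m}$.

Let $J=C_2\ell$. Let $\omega^\pm(z)$ be the transport of $\tilde\omega(f^{\pm J}z)$ to time $0$, and let $K^\pm(z)$ be its span. Let $G$ be the set where $\omega^+$ is $s$-tame, $\omega^-$ is $u$-tame and $\dist(K^+,K^-)\le e^{-\ell}$. Put $D=M\setminus G$.

\begin{lemma}\label{rare}
If $C_2$ and then $P'$ are large enough, then for each $1\le p\le\ell$ there is a set $H$ with $\mu(H)\le p/\ell$ such that, uniformly in $p$,
$$\mathbb E(\ind_D\mid\F_p)\le o(1)+\ind_H .$$
\end{lemma}

\begin{proof}
Let $0\le j\le\ell$. By Lemma~\ref{ambient}(i), for most $w$ the fields $\tilde\omega$ and $\tilde\omega_j$, normalized to have length one at $w$, have norm $\less1$ on $B(w,e^{-C\ell})$. By Lemma~\ref{ambient}(ii), for most $w$ we also have $|\tilde\omega\times\tilde\omega_j|\less e^{-P'\ell}$ on half of $B(w,e^{-(C+1)\ell})$. Lemma~\ref{prop} extends this to the whole ball, with a smaller exponent. Thus there is a set $F_j\in\F_{C'\ell}$ of measure $o(1)$ such that for $w\notin F_j$,
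\begin{equation}\label{far}
\dist\bigl(\tilde K(w),\tilde K(f^jw)A^{(j)}(w)\bigr)\le e^{-cP'\ell},
\end{equation}
and $\tilde\omega$ has roughness at most $3\ell$ along both foliations at $w$ and at $f^jw$. The constants $C'$ and $c$ do not depend on $C_2$ or $P'$. We fix $C_2>C'+3C_0+3$, and then take $P'$ to be a large multiple of $C_2$.

Let $D_0$ be the set where $\dist(K^+,K^-)>e^{-P'\ell/2}$. By Lemma~\ref{ambient}(ii) with $j=2J$, it has measure $o(1)$. Suppose that $z\notin D_0$ and $f^{\pm J}z\notin F_j$. By \eqref{far}, the spaces $K^\pm(f^jz)$ are within $e^{-2\ell}$ of the transports of $K^\pm(z)$. By Lemma~\ref{growth}, it follows that $f^jz\in G$, outside of a set of measure $2/n$.

Let $H\in\F_p$. The events $f^{\pm J}z\in F_j$ and $f^jz\in H$ depend on disjoint time intervals. By \eqref{mix},
$$\mu(D\cap H)\le\mu(D_0\cap f^{-j}H)+o(1)\,\mu(H)+2/n .$$
Now average over $j\in3p\Z\cap[0,\ell]$. By \eqref{mix} again, the average of the functions $\ind_{f^{-j}H}$ has $L^2$ norm at most $C(\mu(H)+p/\ell)$. The Cauchy--Schwarz inequality gives
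$$\mu(D\cap H)\le\varepsilon\,(\mu(H)+p/\ell),\qquad\varepsilon=o(1).$$
Take for $H$ the set where the conditional expectation exceeds $2\varepsilon$.
\end{proof}

Let $q\in[m,\ell/\log n]$ be a power of two. Partition $M$ into the Voronoi cells of a maximal $e^{-q}$-separated set. To each cell whose center satisfies the density hypothesis of Proposition~\ref{count} we attach the polynomial $\Phi$ given by part (b). The \emph{local field} $K_q(z)$ is the span of $\Phi(z)$, where $\Phi$ is attached to the cell of $z$. Elsewhere $K_q$ is undefined.

\begin{lemma}\label{links}
There are constants $c_1$ and $C_3$ such that, if $\eta$ is small and $P$ is large, there are sets $H_q\in\F_{C_3q}$, the \emph{holes}, with $\mu(H_q)\less q/\ell$ and with the following property. Let $j\in\{0,\pm q\}$ and $q'\in\{q,q/2\}$, with $q'\ge m$. For $z\notin H_q$, outside of a further set of measure $\less n^{-3}$, the spaces $K_q(z)$ and $K_{q'}(f^jz)$ are defined, and their transports to time $0$ are within $e^{-c_1Pq}$ of each other.
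\end{lemma}

\begin{proof}
Call $w$ \emph{sound} if the following hold for each pair $(j,q')$, where $w'=f^jw$ and $\rho=e^{-q'}$:
\begin{itemize}
\item $w'\in G$, and $G$ fills half of $W^s(w',\rho)$;
\item $G$ has density at least $1-c\delta_0$ in $B(w',2C_*\rho)$;
\item the transport of $K^+(w')$ to time $0$ is within $e^{-\ell}$ of $K^+(w)$.
\end{itemize}
Let $S_z=B(z,e^{-Cq})$, with $C$ large, and let $2S_z$ be its double. We claim that half of $S_z$ is sound, for $z$ outside of a set of measure $\less q/\ell$.

The last condition holds unless $f^Jw$ or $f^{J-q}w$ lies in $F_q$. By \eqref{mix}, it fails on a proportion $o(1)$ of every $S_z$. For the other conditions, let $\Av_\rho\phi(w)$ be the sum of $\phi(w)$ and of the averages of $\phi$ over $W^s(w,\rho)$ and over $B(w,2C_*\rho)$. By (B2),
$$\int\phi\,\Av_\rho\psi\,d\mu\le C\int\psi\,\Av_\rho\phi\,d\mu\qquad(\phi,\psi\ge0).$$
Let $C_3$ be a large integer, and let $w,w''$ lie in one atom of $\F_{C_3q}$. Their stable discs are graphs whose distance is much smaller than the distance from $f^jS_z$ to the complement of $f^j(2S_z)$. Therefore
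$$\Av_\rho\ind_{f^jS_z}(w)\le C\,\Av_{2\rho}\ind_{f^j(2S_z)}(w'').$$
With $g=\mathbb E(\ind_D\mid\F_{C_3q})$, these two inequalities give
$$\frac1{\mu(S_z)}\int_{f^jS_z}\Av_\rho\ind_D\,d\mu\le\frac C{\mu(S_z)}\int_{f^j(2S_z)}\Av_{2\rho}\,g\,d\mu .$$
By Lemma~\ref{rare}, the right side is at most $o(1)$ plus a function of $z$ whose integral is at most $Cq/\ell$. The claim follows from Markov's inequality.

Let $H_q$ be the union of the atoms of $\F_{C_3q}$ that are contained in the exceptional set of the claim. If $z\notin H_q$, then a definite proportion of $2S_z$ is sound. In particular, polynomials $\Phi$ and $\Phi'$ are attached to the cell of $z$ at scale $q$ and to the cell of $f^jz$ at scale $q'$. Let $\Psi(w)$ be the $\times$ product of $\Phi(w)$ with the transport of $\Phi'(f^jw)$.

By Proposition~\ref{count}(b)(i), $\Psi$ has norm at most $e^{Cq}$ on the ball that is $e^q$ times larger than $2S_z$. By (iii), $|\Psi|\le e^{Cq-Pq/2}$ at the sound points of $2S_z$. Lemma~\ref{prop} gives $|\Psi(z)|\le e^{-cPq}$. By (ii), outside of a set of measure $\less n^{-3}$, both $|\Phi(z)|$ and $|\Phi'(f^jz)|$ are at least $e^{-\eta Pq}$. The lemma follows with $c_1=c/2$, provided $\eta\le c/10$.
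\end{proof}

The constant $C_3$ depends only on the base dynamics. We now fix $c_0$ so small that the atoms of $\F_{C_3m}$ have measure at least $n^{-1/4}$. Since $\mu(H_m)\less m/\ell$, it follows that
\begin{equation}\label{noholes}
H_m=\emptyset .
\end{equation}

The mirror construction, with the same cells, gives spaces $K_q^*(z)\subset\R^d$ and holes $H^*_q$. For a space of covectors $K$ and a space of vectors $K^*$, put
$$\Delta(K,K^*)=\max\{|\zeta(v)|:\ v\in K^\perp,\ \zeta\in(K^*)^\perp,\ |v|,|\zeta|\le1\}.$$
This function is Lipschitz, and transport over $j$ steps changes it by a factor at most $e^{C|j|}$.

\begin{lemma}\label{bottom}
If $\eta$ is small and $P$ is large, the following hold.
\begin{enumerate}
\item[(a)] Outside of a set of measure $n^{-1/2}$, in every interval of a given admissible length in $[-n,n]$, most $j\in m\Z$ satisfy $|\zeta A^{[j-m,j]}|\le e^{-\gamma m/3}|\zeta|$ for $\zeta\in K_m(f^jz)$.
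\item[(b)] The set where $\Delta(K_m,K_m^*)\le e^{-c_1Pm/3}$ has measure at most $n^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For most $z$, the space $K_m(z)$ is within $e^{-Pm/2}$ of $K^+(z)$ by Proposition~\ref{count}(b), and $K^+(z)$ is within $e^{-\ell}$ of the slow space $\tilde K(z)$. By (i) and (ii) of that proposition, for most $z$ the field $K_m$ varies by less than $e^{-Pm/2}$ on $B(z,e^{-Pm})$. So the required inequality at $j=0$ holds outside of a set of measure $o(1)$ in $\F_{CPm}$. Now use the counting principle.

(b) Suppose that (b) fails. Identify vectors with covectors, and let $\Pi$ and $\Pi^*$ be the orthogonal projections onto $K_m^\perp$ and $(K_m^*)^\perp$. On each cell, $\Xi=|\Phi|^2|\Phi^*|^2\,\Pi^*\Pi$ is a polynomial in $\Phi$ and $\Phi^*$. It has norm $\less1$ on $B(z_0,e^{-(1-\beta)m})$, and
$$e^{-4\eta Pm}\Delta\le\norm\Xi\le\Delta ,$$
where the first inequality holds outside of a set of density $\less n^{-3}$.

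In some cell $V$ we have $\Delta\le e^{-c_1Pm/3}$ on a set of density $n^{-2}$. We apply Lemma~\ref{prop} to $\Xi$ and find that $\Delta\le e^{-cPm}$ on $V$, outside of a set of measure $\less n^{-3}$. Let $j=3C_3m$. By \eqref{noholes}, we can apply Lemma~\ref{links} $3C_3$ times, which gives the same statement on $f^jV$ with a smaller $c$.

Every cell contains an atom of $\F_{C_3m}$. By \eqref{mix}, $f^jV$ therefore meets every cell in measure at least $n^{-1/2}/2$. A second application of Lemma~\ref{prop} shows that $\Delta\le e^{-m}$ for most points of $M$.

For most points, $A^{[-m,0]}$ contracts $K_m$ and $A^{[0,m]}$ contracts $K_m^*$, as in (a). Hence
$$\norm{A^{[-m,m]}}\le e^{o(m)}\bigl(\Delta+e^{-\gamma m/3}\bigr)$$
for most points. This contradicts \eqref{typical}.
\end{proof}

\section{The measure of the critical set}\label{critical}

\begin{definition}
A point is \emph{$(a,\tau,T)$-critical} if it carries a solution $v$ that is $(a,\tau)$-steady on $[-T,0]$ and a dual solution $\chi$ that is $(a,\tau)$-steady on $[0,T]$, with $|\chi_0(v_0)|\le e^{-T}|\chi_0||v_0|$.
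\end{definition}

\begin{proposition}\label{wegner}
Let $a=o(1)$ and let $\tau\ll T$ be admissible. The set of $(a,\tau,T)$-critical points has measure at most
$$(\tau/T)^{30}+\bigl(T\log^2n/\ell\bigr)^2 .$$
\end{proposition}

An orbit segment of length $T$ meets a hole with probability about $T/\ell$. It is the square in the second term that makes the induction work.

\begin{proof}
We may assume $T\le\ell/\log n$. Let $R=T/\tau$ and $t=\tau R^{1/10}$. Choose powers of two $Q_1\asymp\tau R^{1/2}$ and $Q_2\asymp\tau R^{3/4}$. Since $R=n^{o(1)}$, sets of measure $\less R^{-40}+n^{-1/2}$ are negligible, and we discard them freely. Among them are the irregular points, the exceptional sets of Lemmas~\ref{growth} and~\ref{bottom}(a), and the further sets of Lemma~\ref{links} at all scales and all times in $[-T,T]$. Let $z$ be critical.

\emph{Step 1: the holes form one cluster.} A \emph{visit} is a pair $(q,j)$ with $m\le q\le Q_2$, $j\in q\Z\cap[-T,T]$ and $f^jz\in H_q\cup H_q^*$. By \eqref{mix}, the probability of two visits with $|j-j'|>2C_3\max\{q,q'\}$ is
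$$\less\sum_{q,q'}\frac Tq\,\frac T{q'}\,\frac q\ell\,\frac{q'}\ell\less\Bigl(\frac{T\log n}\ell\Bigr)^2 .$$
We exclude this event. Let $j_0$ be the time of a visit with the smallest $q$. Then every visit satisfies $|j-j_0|\le2C_3q$.

If $|j_0|\le Q_2$, put $Q=Q_2$. If $|j_0|>Q_2$, or if there is no visit, put $Q=Q_1$ and redefine $j_0=0$. Let
$$T_1=(2C_3+3)Q,\qquad X'=C_4T_1,\qquad X=C_5T_1,\qquad T_2=C_6T_1,$$
where the integers $C_4,C_5,C_6$ are chosen large, in this order. Note that $t\ll Q$ and $T_2\ll T$. In both cases $j_0\in m\Z$, $|j_0|\le Q$, and
\begin{equation}\label{cluster}
\text{every visit with $q\le Q$ and $|j|\le2T_2$ satisfies }|j-j_0|\le2C_3q .
\end{equation}
Indeed, in the second case there is no such visit, because $T_2\ll Q_2$. We treat the two values of $Q$ separately.

\emph{Step 2: transport into the cluster.} Let $\mathbf K_j$ be the transport of $K_Q(f^{-T_1}z)$ to time $j$. We claim that
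\begin{equation}\label{chain}
\dist\bigl(\mathbf K_j,K_m(f^jz)\bigr)\le e^{-c_1Pm/2}\quad\text{for $j=j_0$ and for }j\in m\Z\cap[-T_2,-T_1].
\end{equation}
Suppose first that $j=j_0$. Let $j_q$ be the largest multiple of $q$ that is less than $j_0-2C_3q$. Move from $-T_1$ to $j_Q$ in steps of length $Q$. Pass from $K_Q$ to $K_{Q/2}$, move on to $j_{Q/2}$ in steps of length $Q/2$, and continue in this way. At scale $m$, move all the way to $j_0$. By \eqref{cluster} and \eqref{noholes}, Lemma~\ref{links} applies to every step. There are at most $C$ steps of scale $q$, all within time $Cq$ of $j$. So the total error at time $j$ is at most
$$\sum_qC\,e^{Cq-c_1Pq}\le e^{-c_1Pm/2}.$$
For $j\in[-T_2,-T_1]$ we argue in the same way, with $j_q$ the largest multiple of $q$ not exceeding $j$. Here $C$ depends on $C_6$, and this is the last requirement on $P$. The order $r$ can now be fixed.

The mirror statement holds for the transports $\mathbf K_j^*$ of $K^*_Q(f^{T_1}z)$.

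\emph{Step 3: the local fields annihilate $v$ and $\chi$.} By \eqref{chain} and Lemma~\ref{bottom}(a), we have $|\zeta A^{[-T_2,-T_1]}|\le e^{-\gamma T_2/5}|\zeta|$ on $\mathbf K_{-T_1}$. Since $v$ is steady,
\begin{equation}\label{three}
|\zeta(v_{-T_1})|\le e^{-\gamma T_2/6}\,|\zeta|\,|v_{-T_1}|\qquad(\zeta\in\mathbf K_{-T_1}).
\end{equation}
The same bound holds for the pairing of $\chi_{T_1}$ with $\mathbf K^*_{T_1}$. Next, apply \eqref{wedge} to the transpose of $A^{[0,T_2]}$, with $w=\chi_{T_2}$ and $\zeta=v_0$. Since $z$ is critical and regular, this gives
\begin{equation}\label{dies}
|v_{T_2}|\le e^{-\gamma T_2/2}\,|v_{-T_1}| .
\end{equation}

\emph{Step 4: two uses of maximality.} By Lemma~\ref{remez}, outside of a negligible set, the polynomial $\Phi$ of scale $Q$ has length at least $e^{-o(Q)}$ times its supremum on the cell. Thus we may assume that, on the ball of radius $e^{-2Q}$ about $f^{-T_1}z$, the field $\Phi$ has norm at most twice its length at the center. The orthogonal projection $\Pi$ onto $K_Q^\perp$ then has norm $\less1$ on this ball. We assume the same for $\Phi^*$ at $f^{T_1}z$.

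The rows of $A^{(T_1+T_2)}$ are pull-backs of constant fields. By Lemma~\ref{growth} and \eqref{regular}, their norms on $W^s(f^{-T_1}z,1)$ are at most $e^{o(T_2)}$. We apply Lemma~\ref{NC} at $f^{-T_1}z$, with $t$ and $X$, to $\Phi$ and to each row. If $\gamma T_2/6\ge C_1X$, then \eqref{three} and \eqref{dies} give its condition (ii). Hence, outside of a negligible set,
$$\norm{A^{[-T_1,T_2]}\,\Pi}\less e^{-X},\qquad\text{where }\Pi=\Pi(f^{-T_1}z).$$
Since $\chi$ is steady, it follows that
$$|\chi_{T_1}A^{[-T_1,T_1]}\,\Pi|=|\chi_{T_2}A^{[-T_1,T_2]}\,\Pi|\le e^{-X/2}|\chi_{T_1}| .$$

We now apply the mirror of Lemma~\ref{NC} at $f^{T_1}z$, with $t$ and $X'$, to $\Phi^*$ and to the columns of the field $(A^{(2T_1)}\Pi)\circ f^{-2T_1}$. Condition (i) holds if $C_4$ is large, and condition (ii) holds if $X\ge2C_1X'$. So, outside of a negligible set, these columns are within $e^{-X'}$ of $\mathbf K^*_{T_1}$. They span $\mathbf K_{T_1}^\perp$. Transporting to time $j_0$, we obtain
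$$\Delta(\mathbf K_{j_0},\mathbf K^*_{j_0})\le e^{CT_1-X'}\le e^{-T_1}.$$
By \eqref{chain} and its mirror, $f^{j_0}z$ lies in the set of Lemma~\ref{bottom}(b). There are fewer than $n$ possible values of $j_0$, so this event is negligible as well.
\end{proof}

\section{The inductive step procedure}\label{induction}

We first explain how steady solutions are joined. In the next two lemmas the point is regular, all intervals lie in $[-3n,3n]$, $a=o(1)$ and $b\ge n^{0.9}$.

\begin{lemma}\label{dom}
Let $v$ be $(a,b)$-steady on $[s,s']$. There is a dual solution $\chi$ such that for all $t\in[s,s']$ and all solutions $w$,
$$1\le|\chi_t||v_t|\le e^{Cb},\qquad\frac{|w_t-\chi(w)v_t|}{|v_t|}\le e^{Cb-\gamma(t-s)/2}\,\frac{|w_s|}{|v_s|}.$$
In particular, $\chi$ is $(a,Cb)$-steady on $[s,s']$.
\end{lemma}

\begin{proof}
Let $\lambda_tv_t$ be the orthogonal projection of $w_t$ onto the line of $v_t$, and put $\chi(w)=\lambda_{s'}$. By \eqref{regular},
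$$\frac{|w_t-\lambda_tv_t|}{|v_t|}=\frac{|w_t\wedge v_t|}{|v_t|^2}\le e^{Cb-\gamma(t-s)/2}\,\frac{|w_s|}{|v_s|}.$$
The increment $|\lambda_{t+1}-\lambda_t|$ is at most $C$ times the left side. Summing the increments proves the second estimate. Starting at $t$ instead of $s$, we get $|\chi(w)|\le e^{Cb}|w_t|/|v_t|$. Since $\chi(v)=1$, the first estimate follows.
\end{proof}

\begin{lemma}\label{glue}
Let $b\ll\tau\ll T$ and $a'=a+Cb/\tau$. Let $I$ be an interval with endpoints in $\tau\Z$. Call a subinterval $[l\tau,(l+2)\tau]$ \emph{bad} if it carries no $(a,b)$-steady solution.
\begin{enumerate}
\item[(a)] If no subinterval is bad, then $I$ carries an $(a',Cb)$-steady solution.
\item[(b)] Suppose that the bad subintervals lie in $[s,s']\subset I$, where $s,s'\in\tau\Z$ and $s'-s\le C\tau$. If $f^sz$ is not $(a',C'\tau,T)$-critical, then $I$ carries an $(a',C'T)$-steady solution.
\end{enumerate}
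\end{lemma}

\begin{proof}
(a) Let $v$ be $(a,b)$-steady on $[s,s+2\tau]$, and let $w$ be $(a,b+2)$-steady on $[s,s+\tau]$. By \eqref{regular}, the ratio $|w_t|/|v_t|$ loses at most a factor $e^{o(\tau)}$ between $s$ and $s+\tau$. Lemma~\ref{dom} at $t=s+\tau$ gives $|\chi(w)|\ge e^{-o(\tau)}|w_s|/|v_s|$. By the same lemma, the ratio stays within a factor $2$ of $|\chi(w)|$ on $[s+\tau,s+2\tau]$. So $w$ is $(a,b+2)$-steady there too. By induction, one solution is $(a,b+2)$-steady on every block $[l\tau,(l+1)\tau]$ of $I$, which proves (a).

(b) By (a), there are steady solutions $w$ to the left of $s$ and $v$ to the right of $s'$. If one side is shorter than $T$, the solution from the other side will do. Otherwise let $\chi$ be the dual solution associated with $v$. It is $(a',C'\tau)$-steady on $[s,s+T]$. Since $f^sz$ is not critical, $|\chi(w)|\ge e^{-2T}|w_{s'}|/|v_{s'}|$. By Lemma~\ref{dom}, $|w_t|/|v_t|$ stays within a factor $2$ of $|\chi(w)|$ for $t\ge s'+CT$. Thus $w$ is the required solution.
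\end{proof}

\begin{proposition}[inductive step]\label{step}
Let $L_1>L_2$ at $(f_\infty,A_\infty)\in\cocycles_d$. There are a neighborhood $\mathcal U$ of this cocycle, $c>0$ and $n_0$ with the following property. If $(f,A)\in\mathcal U$, $n\ge n_0$ and $L_1^{(n)}(f,A)\ge L_1(f_\infty,A_\infty)-c$, then
\begin{equation}\label{stepeq}
\int\Bigl|\frac1{n'}\log\norm{A^{(n')}}-L_1^{(n)}(f,A)\Bigr|\,d\mu\le n^{-c}\qquad\text{for all }n'\in[n,2n].
\end{equation}
\end{proposition}

\begin{proof}
Suppose not. Then there are counterexamples $(f_\nu,A_\nu)\to(f_\infty,A_\infty)$ with $c=1/\nu$ and $n_\nu\ge\nu^\nu$. After normalization they satisfy \eqref{standing}, so the previous sections apply along a subsequence. Choose $\kappa=o(1)$ with $\kappa\ge4/\nu$ and $\ell':=n^{1-\kappa}\le\ell/\log^2n$.

\emph{The scales.} Let $\tau_0=n^{1-15\kappa}$ and $a_0=0$. By \eqref{typical} and \eqref{regular}, there is $b_0$ with $n^{0.9}\le b_0\ll\tau_0$ such that most points carry a $(0,b_0)$-steady solution on $[0,2\tau_0]$. Choose integers $R_0\to\infty$ so slowly that the exceptional measure is at most $R_0^{-10}$ and that $\tau_0R_0^8\le\ell'$. Define
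\begin{gather*}
\tau_{i+1}=R_i\tau_i,\qquad R_{i+1}=\lceil R_i^{6/5}\rceil,\\
a_{i+1}=a_i+Cb_i/\tau_i,\qquad b_{i+1}=CR_i^{1/2}\tau_i .
\end{gather*}
Then $b_i/\tau_i$ and $a_i$ are $o(1)$, uniformly in $i$. Let $p_i$ be the measure of the set of points that carry no $(a_i,b_i)$-steady solution on $[0,2\tau_i]$. We claim that
\begin{equation}\label{recursion}
p_i\le R_i^{-10}\ \text{ and }\ \tau_iR_i^8\le\ell'\quad\Longrightarrow\quad p_{i+1}\le R_{i+1}^{-10}.
\end{equation}

If one point of an atom of $\F_{C\tau_i}$ carries an $(a_i,b_i)$-steady solution on $[0,2\tau_i]$, then every point of that atom carries an $(a_i,b_i+1)$-steady one. We therefore use Lemma~\ref{glue} on $[0,2\tau_{i+1}]$ with $b=b_i+1$ and $T=R_i^{1/2}\tau_i$. By \eqref{mix}, the probability of two bad subintervals at distance more than $C\tau_i$ is at most $CR_i^2p_i^2$. There are $O(R_i)$ possible positions for $s$. Hence Proposition~\ref{wegner} gives
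$$p_{i+1}\le CR_i^{-18}+CR_i\Bigl(R_i^{-15}+R_i\,(\tau_i/\ell')^2\Bigr)+n^{-1/2}\le CR_i^{-14},$$
where we used $R_i=n^{o(1)}$. This proves \eqref{recursion}.

Stop at the first $i$ with $\tau_iR_i^8>\ell'$, and put $\tau=\tau_i\le\ell'$. Since $\tau_i\le\tau_0R_i^5$, we have $R_i^{13}>\ell'/\tau_0$, so $R_i\ge n^\kappa$. Therefore
$$\frac n\tau\,p_i\le\frac n{\ell'}\,R_i^{-2}\le n^{-\kappa}.$$

\emph{The Avalanche Principle.} Outside of a set of measure $Cn^{-\kappa}$, the point is regular and every interval $[l\tau,(l+2)\tau]\subset[0,3n]$ carries an $(o(1),o(\tau))$-steady solution. The matrices $g_l=A^{[l\tau,(l+1)\tau]}$ then satisfy
$$\norm{g_l}=e^{o(\tau)},\qquad\norm{g_{l+1}g_l}=e^{o(\tau)},\qquad\norm{\wedge_2g_l}\le e^{-\gamma\tau/2}.$$
Put $\psi=\frac1\tau\bigl(\log\norm{A^{(2\tau)}}-\log\norm{A^{(\tau)}}\bigr)$. By Proposition~\ref{AP}, at these points
$$\frac1{n'}\log\norm{A^{(n')}}=\frac\tau{n'}\sum_{0\le l<n'/\tau}\psi\circ f^{l\tau}+O(\tau/n)\qquad(n\le n'\le2n).$$
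The function $\psi$ is bounded, and it is within $e^{-\tau}$ of an $\F_{C\tau}$-measurable function. By \eqref{mix}, the average on the right has variance at most $C\tau/n\le Cn^{-\kappa}$. Thus
$$\int\Bigl|\frac1{n'}\log\norm{A^{(n')}}-\int\psi\,d\mu\Bigr|\,d\mu\le Cn^{-\kappa/2}\le Cn^{-2/\nu}\ll n^{-1/\nu}.$$
The case $n'=n$ allows us to replace $\int\psi\,d\mu$ by $L_1^{(n)}$. So \eqref{stepeq} holds, a contradiction.
\end{proof}

\section{General continuity theorem and modulus of continuity}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $L_k>L_{k+1}$ at $(f_\infty,A_\infty)$. Replacing $A$ by $\wedge_kA$, we may assume that $k=1$. Take $\mathcal U$, $c$ and $n_0$ from Proposition~\ref{step}. Increase $n_0$ until $\sum_{j\ge0}(2^jn_0)^{-c}<c/2$. Then shrink $\mathcal U$ so that it is $C^1$-bounded, $A^{-1}$ is bounded on it, and $L_1^{(n_0)}\ge L_1(f_\infty,A_\infty)-c/2$ throughout $\mathcal U$.

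Estimate \eqref{stepeq} implies $|L_1^{(2n)}-L_1^{(n)}|\le n^{-c}$. By induction, the hypothesis of Proposition~\ref{step} holds at every scale $n=2^jn_0$. Summing over the scales gives $|L_1^{(n)}-L_1|\le Cn^{-c}$ for these $n$. Together with \eqref{stepeq}, this proves (1).

If two cocycles in $\mathcal U$ are at $C^0$ distance $h$, then their exponents $L_1^{(n)}$ differ by at most $e^{Cn}h$. By (1),
$$|L_1(f,A)-L_1(f',A')|\le e^{Cn}h+2Cn^{-c}.$$
The choice $n=\lceil\frac1{2C}\log\frac1h\rceil$ proves (2).

Finally, fix any point of $\cocycles_d$. Each $\Lambda_k$ is an infimum of continuous functions, so it is upper semicontinuous. By (2), it is continuous at the given point if $L_k>L_{k+1}$ there. The functions $\Lambda_0=0$ and $\Lambda_d=\int\log|\det A|\,d\mu$ are continuous as well. Any other $k$ lies between two consecutive indices $k_1<k_2$ of these kinds. By concavity in $k$,
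$$\Lambda_k\ge\frac{k_2-k}{k_2-k_1}\,\Lambda_{k_1}+\frac{k-k_1}{k_2-k_1}\,\Lambda_{k_2}$$
on $\cocycles_d$, with equality at the given point. Hence $\Lambda_k$ is also lower semicontinuous there, and all $L_k=\Lambda_k-\Lambda_{k-1}$ are continuous.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Embed $M$ in $\R^l$, with normal bundle $E$. For $\varepsilon>0$ define an automorphism of $\R^{2l}$ by
\begin{gather*}
A_f(z)\colon(T_zM\oplus E_z)\oplus(T_{fz}M\oplus E_{fz})\to(T_{fz}M\oplus E_{fz})\oplus(T_zM\oplus E_z),\\
(v,u,v',u')\mapsto(Df\,v,\ \varepsilon u',\ \varepsilon Df^{-1}v',\ \varepsilon u).
\end{gather*}
The map $f\mapsto(f,A_f)\in\cocycles_{2l}$ is continuous. This cocycle preserves the splitting $TM\oplus(E\oplus\R^l)$. It equals $Df$ on the first bundle and has norm $O(\varepsilon)$ on the second. For small $\varepsilon$, and for all $f$ near a given diffeomorphism, its largest $\dim M$ exponents are therefore those of $Df$. Now apply Theorem~\ref{main}.
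\end{proof}

\begin{thebibliography}{99}

\bibitem{AEV} A. Avila, A. Eskin and M. Viana, \emph{Continuity of the Lyapunov exponents of random matrix products}, arXiv:2305.06009.

\bibitem{BBB} L. Backes, A. Brown and C. Butler, \emph{Continuity of Lyapunov exponents for cocycles with invariant holonomies}, J. Mod. Dyn. \textbf{12} (2018), 223--260.

\bibitem{Bar} P. G. Barrientos, \emph{Pointwise H\"older continuity of Lyapunov exponents of random matrix products}, arXiv:2610.12698.

\bibitem{BoV} J. Bochi and M. Viana, \emph{The Lyapunov exponents of generic volume-preserving and symplectic maps}, Ann. of Math. \textbf{161} (2005), 1423--1485.

\bibitem{BV} C. Bocker-Neto and M. Viana, \emph{Continuity of Lyapunov exponents for random two-dimensional matrices}, Ergodic Theory Dynam. Systems \textbf{37} (2017), 1413--1442.

\bibitem{BJ} J. Bourgain and S. Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. \textbf{108} (2002), 1203--1218.

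\bibitem{Bow} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{BS} M. Brin and G. Stuck, \emph{Introduction to dynamical systems}, Cambridge University Press, 2002.

\bibitem{BLT} D. Burguet, G. Liao and Y. Tong, \emph{Entropic continuity of Lyapunov exponents in arbitrary dimension}, arXiv:2611.34165.

\bibitem{But} C. Butler, \emph{Discontinuity of Lyapunov exponents near fiber bunched cocycles}, Ergodic Theory Dynam. Systems \textbf{38} (2018), 523--539.

\bibitem{BCS} J. Buzzi, S. Crovisier and O. Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. \textbf{230} (2022), 767--849.

\bibitem{vDK} H. von Dreifus and A. Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. \textbf{124} (1989), 285--299.

\bibitem{DK} P. Duarte and S. Klein, \emph{An abstract continuity theorem of the Lyapunov exponents}, arXiv preprint, 2014.

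\bibitem{DKbook} P. Duarte and S. Klein, \emph{Lyapunov exponents of linear cocycles: continuity via large deviations}, Atlantis Press, 2016.

\bibitem{FM} C. Freijo and K. Marin, \emph{Continuity of Lyapunov exponents for non-uniformly fiber-bunched cocycles}, arXiv:1910.14102.

\bibitem{FK} H. Furstenberg and Y. Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. \textbf{46} (1983), 12--32.

\bibitem{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. \textbf{154} (2001), 155--203.

\bibitem{J} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana \textbf{4} (1988), 187--193.

\bibitem{dlL} R. de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. \textbf{150} (1992), 289--320.

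\bibitem{PRH} E. Pujals and F. Rodriguez Hertz, \emph{Critical points for surface diffeomorphisms}, J. Mod. Dyn. \textbf{1} (2007), 615--648.

\bibitem{TV} E. H. Y. Tall and M. Viana, \emph{Moduli of continuity for the Lyapunov exponents of random $\GL(2)$-cocycles}, Trans. Amer. Math. Soc. \textbf{373} (2020), 1343--1383.

\bibitem{WY} Y. Wang and J. You, \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles}, Duke Math. J. \textbf{162} (2013), 2363--2412.

\bibitem{Y1} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300.

\bibitem{Y2} Y. Yomdin, \emph{Remez-type inequality for smooth functions}, arXiv:1306.3641.

\end{thebibliography}

\end{document}
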